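\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[a4paper,left=2.8cm,right=2.8cm,top=3cm,bottom=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{knowntheorem}{Theorem}
\renewcommand{\theknowntheorem}{\Alph{knowntheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Emph}[1]{\textbf{#1}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\EE}{\mathbb{E}}
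\newcommand{\isdef}{\coloneqq}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclareMathOperator{\cayley}{Cay}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\amp}{amp}
\newcommand{\av}{\mathsf{E}}
\newcommand{\Rin}{R^{\mathsf{in}}}
\newcommand{\Rout}{R^{\mathsf{out}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Typical lattice gas automata are mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that chaos is the typical behaviour of reversible lattice gas cellular automata on every Cayley graph with a non-trivial percolation threshold. More precisely, as the alphabet grows, all but a vanishing fraction of the local rules define automata that are mixing of all orders for the uniform Bernoulli measure. On $\ZZ^d$ with $d\geq2$, they are Kolmogorov automorphisms with exponential decay of correlations. It follows that a countable group admits a mixing cellular automaton if and only if it is not locally finite, which answers a question of Barbieri, Garc\'ia-Ramos and Taati. The proof is a Peierls argument for complex amplitudes, and it applies equally to time-periodic quantum circuits.

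\medskip\noindent
\emph{Keywords:} cellular automata, group theory, percolation, mixing, Kolmogorov property, sensitivity, expanders, quantum circuits.

\smallskip\noindent
\emph{MSC2020:} \textit{Primary:} 37B15, 37A25. \textit{Secondary:} 60K35, 82C20.

\vspace{-2em}
\renewcommand{\contentsname}{}
{\footnotesize\tableofcontents}
\end{abstract}

\section{Introduction}

A cellular automaton (CA) updates a configuration of symbols on a group by applying the same local rule at every site. Reversible CA preserve the uniform Bernoulli measure, and they are among the simplest models of a conservative system with infinitely many degrees of freedom (see~\cite{CC2010,Taati} for background). In this paper, we use percolation to prove that a large class of them is chaotic.

Chaos comes in several strengths. A weak form is Gilman's \emph{sensitivity with respect to a measure}~\cite{Gilman}: two independent random initial conditions can almost surely be told apart by watching a fixed finite region. A much stronger form is \emph{mixing}, which says that observations made at distant times are nearly independent. Stronger still is the \emph{Kolmogorov property}, which says that every non-trivial observation keeps producing information at a positive rate. At the opposite end lies equicontinuity with respect to a measure. Gilman showed that on $\ZZ$, every CA is either sensitive or equicontinuous with respect to any given Bernoulli measure. Barbieri, Garc\'ia-Ramos and Taati determined the scope of this dichotomy~\cite{BGT}.

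\begin{knowntheorem}[Gilman's dichotomy on groups]\label{thm:BGT}
A countable group $\GG$ is locally virtually cyclic if and only if every CA on $\GG$ is, for every Bernoulli measure $\mu$, either $\mu$-sensitive or $\mu$-equicontinuous.
\end{knowntheorem}

\noindent Their counterexamples transmit information along a percolation cluster but are not sensitive. They asked whether infinite finitely generated torsion groups admit any CA that is sensitive with respect to the uniform measure~\cite[Section~6.1]{BGT}.

The difficulty is that proofs of chaos for CA tend to rely on an exact structure. Mixing is known for rules that are permutive in an extremal variable~\cite{Willson,SR1991,Shereshevsky,Kleveland,Chang}, and for many linear rules~\cite{SR1988,ChangChang}. Correlations can also be computed for dual-unitary circuits and their classical counterparts~\cite{BKP,BP}. These structures use a direction in which information can be followed exactly, and a torsion group offers no obvious such direction. Moreover, a rule chosen at random has none of them. To our knowledge, even on $\ZZ^2$ it was not known whether a typical reversible lattice gas rule is ergodic. We are led to the following question.

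\begin{question}
Which groups admit a mixing CA? Is mixing exceptional or typical?
\end{question}

We answer the second part for the standard family of reversible CA known as lattice gases or partitioned CA~\cite{HPP,MH}. No conservation law is imposed.

\begin{example}[Lattice gas]\label{exp:gas}
Let $S$ be a finite symmetric generating set of a group $\GG$, not containing the identity. Let $Q$ be a set with $q\geq2$ elements, and let $A\isdef Q^S$. A \emph{gate} is a permutation $\pi$ of $A$. The \emph{lattice gas} with gate $\pi$ is the reversible CA $\varphi_\pi\colon A^\GG\to A^\GG$ given by
\[
\varphi_\pi(x)_g(s)\isdef \pi(x_{gs})(s^{-1}),\qquad\text{for $g\in\GG$ and $s\in S$.}
\]
We think of $x_g(s)$ as a symbol that arrives at $g$ from $gs$. At each step, every site applies $\pi$ to the symbols it receives, and sends one of the resulting symbols to each neighbour.
\end{example}

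Our criterion involves a single number attached to the gate. Let $a$ be uniformly distributed in $Q^S$. For $s\in S$, let $\rho_s(\pi)$ be the maximal correlation between $a_{S\setminus\{s\}}$ and $\pi(a)_{S\setminus\{s\}}$. That is,
\[
\rho_s(\pi)\isdef\sup\,\abs[\big]{\EE\big[f(a)f'(\pi(a))\big]},
\]
where $f$ and $f'$ range over the functions of mean $0$ and variance at most $1$ that do not depend on the coordinate $s$. We call $\rho(\pi)\isdef\max_s\rho_s(\pi)$ the \emph{reflection coefficient} of $\pi$. It is small when certain $q$-regular bipartite graphs associated to $\pi$ are good expanders.

\begin{theorem}\label{thm:mixing}
Let $\GG$ be a finitely generated group that is not virtually cyclic, and let $S$ be as in Example~\ref{exp:gas}. There is a constant $\rho_0=\rho_0(\GG,S)>0$ such that every lattice gas with $\rho(\pi)\leq\rho_0$ is mixing of all orders for the uniform Bernoulli measure, and satisfies the central limit theorem for local observables. The proportion of gates with $\rho(\pi)\leq\rho_0$ is $1-O(1/q)$.
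\end{theorem}

\noindent We prove this in Section~\ref{sec:mixing}. The hypothesis on $\GG$ enters only through the fact that its percolation threshold is non-trivial~\cite{DGRSY}.

In Section~\ref{sec:exponential}, we obtain more under a geometric assumption. By a \emph{cone} we mean a subgraph isomorphic to the quadrant $\NN^2$ or to the rooted binary tree. The standard Cayley graph of $\ZZ^d$ contains a cone when $d\geq2$. So do suitable Cayley graphs of the first Grigorchuk group and of every finitely generated nonamenable group (Remark~\ref{rem:cones}).

\begin{theorem}\label{thm:K}
Suppose that the Cayley graph of $(\GG,S)$ contains a cone. There is a constant $\rho_1=\rho_1(\abs{S})>0$ such that every lattice gas $\varphi$ with $\rho(\pi)\leq\rho_1$ has the Kolmogorov property for the uniform Bernoulli measure $\mu$. Moreover, for every finite $F\subseteq\GG$ there is a constant $C_F$ such that
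\[
\abs[\Big]{\int f\cdot(f'\circ\varphi^n)\dd\mu-\int f\dd\mu\int f'\dd\mu}\leq C_F\,2^{-n}\,\norm{f}_\infty\norm{f'}_\infty
\]
for all $n\geq1$ and all $f,f'$ that depend only on the sites in $F$. The proportion of gates with $\rho(\pi)\leq\rho_1$ is $1-O(1/q)$.
\end{theorem}

In Section~\ref{sec:countable}, we deduce two characterizations. The first answers the question about torsion groups in a strong form. The second answers the question about reversible CA in~\cite[Section~6.5]{BGT}.

\begin{theorem}\label{thm:groups}
For a countable group $\GG$, the following are equivalent:
\begin{enumerate}[label={\textup{(\roman*)}},nosep]
\item $\GG$ is not locally finite;
\item $\GG$ admits a reversible CA that is mixing of all orders for the uniform Bernoulli measure;
\item $\GG$ admits a CA that is sensitive with respect to the uniform Bernoulli measure;
\item $\GG$ admits a sensitive CA.
\end{enumerate}
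\end{theorem}

\begin{theorem}\label{thm:reversible}
A countable group admits a reversible CA that is neither sensitive nor equicontinuous with respect to the uniform Bernoulli measure if and only if it is not locally virtually cyclic.
\end{theorem}

Let us describe the idea of the proofs. We expand a correlation as a sum over the possible histories of the support of an observable. The region visited by a history has an outer boundary, and the support must be reflected at every site of this boundary. Adding up the absolute values of the terms would be useless, since the number of histories grows exponentially with time. Instead, we use the Schwarz lemma to show that the \emph{total} contribution of the histories with a given boundary is exponentially small in the size of that boundary, uniformly in time. A theorem of Easo, Severo and Tassion~\cite{EST} then allows us to sum over the boundaries, as in the classical argument of Peierls.

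Expansions over supports are familiar from the study of operator spreading in quantum circuits (see e.g.,~\cite{NVH}). Kos, Bertini and Prosen~\cite{KBP} studied path expansions around dual-unitary circuits. Whether such perturbative expansions converge in general is raised in the survey~\cite{BCP}. Percolation was used to propagate information in linear CA in~\cite{BGT}, and in Clifford circuits in~\cite{FRTPM}. Our estimates use only the Hilbert space structure, and in Section~\ref{sec:quantum} we apply them to time-periodic circuits with Haar-random gates. On $\ZZ^d$ with $d\geq2$ and for every large enough local dimension, these circuits are almost surely mixing, so they are not many-body localized. Open questions are collected in Section~\ref{sec:remarks}.

\section{Preliminaries}

We write $F\Subset X$ when $F$ is a finite subset of $X$, and $\NN\isdef\{0,1,2,\ldots\}$.

\subsection{Graphs and groups}

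The letter $\GG$ always denotes a countable group, with identity $e$. It is \Emph{locally finite} (respectively, \Emph{locally virtually cyclic}) if each of its finitely generated subgroups is finite (respectively, has a cyclic subgroup of finite index).

Whenever a generating set $S$ is mentioned, $\GG$ is infinite, $S$ is finite and symmetric, $e\notin S$, and $\Delta\isdef\abs{S}\geq2$. The \Emph{Cayley graph} $\cayley(\GG,S)$ has the elements of $\GG$ as its \Emph{sites}, and its set of directed edges is $E\isdef\{(g,gs):g\in\GG,\,s\in S\}$. The word length of $g$ is denoted by $\abs{g}$. We let $\In(v)$ and $\Out(v)$ be the sets of edges that enter and leave a site $v$, and set $\In(F)\isdef\bigcup_{v\in F}\In(v)$.

The \Emph{hull} of a set $\Omega\Subset\GG$ is the union of $\Omega$ and the finite connected components of $\GG\setminus\Omega$. An \Emph{island} is a finite connected set that contains $e$ and equals its hull. The hull of a finite connected set containing $e$ is an island. In particular, the hulls of the balls around $e$ form an increasing sequence of islands that exhausts $\GG$, and we write $\Lambda\uparrow\GG$ for limits along this sequence. The \Emph{boundary} $\partial K$ of an island $K$ is the set of sites of $K$ that have a neighbour outside $K$.

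\subsection{Cellular automata}

An \Emph{alphabet} is a finite set $A$ with at least two elements. A \Emph{cellular automaton} on $\GG$ is a map $\varphi\colon A^\GG\to A^\GG$ of the form $\varphi(x)_g=\lambda\big((x_{gh})_{h\in M}\big)$, where $M\Subset\GG$ and $\lambda\colon A^M\to A$ is the \Emph{local rule}. It is \Emph{reversible} if it is bijective. From now on, $\mu$ is the uniform Bernoulli measure on $A^\GG$. An \Emph{observable on $F$} is a function $A^\GG\to\CC$ that depends only on $x_F$. It is \Emph{local} if $F$ is finite.

Following~\cite{BGT}, the \Emph{stability set} of a configuration $x$ with respect to $F\Subset\GG$ is
\[
C(x,F,\varphi)\isdef\{y\in A^\GG:\varphi^t(y)_F=\varphi^t(x)_F\text{ for all }t\geq0\}.
\]
The CA is \Emph{sensitive} if for some $F$ all these sets have empty interior, and \Emph{$\mu$-sensitive} if for some $F$ they are all null. It is \Emph{$\mu$-equicontinuous} if for every $F$ and almost every $x$, the set $C(x,F,\varphi)$ has positive measure.

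Suppose that $\varphi$ is reversible and preserves $\mu$. It is \Emph{mixing of all orders} if, for all $k$ and all bounded measurable $f_1,\ldots,f_k$,
\[
\int\prod_{i=1}^k f_i\circ\varphi^{t_i}\dd\mu\longrightarrow\prod_{i=1}^k\int f_i\dd\mu\qquad\text{as }\min_i(t_{i+1}-t_i)\to\infty.
\]
By approximation in $L^1$, it is enough to check this for local observables. The case $k=2$ is called \Emph{mixing}. We say that $\varphi$ satisfies the \Emph{central limit theorem} if, for every real local observable $f$ of mean zero, $n^{-1/2}\sum_{t=0}^{n-1}f\circ\varphi^t$ converges in distribution to a centered (possibly degenerate) normal law. Finally, $\varphi$ has the \Emph{Kolmogorov property} if every partition into two sets of positive measure has positive entropy under $\varphi$. By the Rokhlin--Sinai theorem, this is equivalent to the usual definition (see~\cite[Section~4.9]{Walters}).

\subsection{Percolation}

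Let $p_{\mathsf c}$ be the \Emph{percolation threshold} of $\cayley(\GG,S)$. Thus, if the sites are kept independently with probability $p>p_{\mathsf c}$, then with positive probability $e$ lies on an infinite self-avoiding path of kept sites. The threshold is \Emph{non-trivial} if $p_{\mathsf c}<1$. This property is the same for site and bond percolation (see~\cite[Chapter~7]{LP}). The following is due to Duminil-Copin, Goswami, Raoufi, Severo and Yadin~\cite{DGRSY}.

\begin{knowntheorem}[Non-trivial percolation]\label{thm:pc}
If $\GG$ is finitely generated and not virtually cyclic, then $p_{\mathsf c}<1$ on each of its Cayley graphs.
\end{knowntheorem}

A \Emph{cutset} is a set of undirected edges whose removal leaves $e$ in a finite component. It is \Emph{minimal} if no proper subset is a cutset. Easo, Severo and Tassion proved the converse of the Peierls argument~\cite{EST}. We state it for Cayley graphs; for $\ZZ^d$ with $d\geq2$ the bound is classical.

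\begin{knowntheorem}[Counting minimal cutsets]\label{thm:EST}
If a Cayley graph has a non-trivial percolation threshold, then there is a constant $c$ such that, for every $m\geq1$, it has at most $c^m$ minimal cutsets of size $m$.
\end{knowntheorem}

Let $K$ be an island. Since $K$ is connected and all components of its complement are infinite, the edges between $K$ and $\GG\setminus K$ form a minimal cutset. This cutset determines $K$ and has at most $\Delta\abs{\partial K}$ edges. Hence:

\begin{observation}\label{obs:islands}
If $\GG$ is not virtually cyclic, there is a constant $\kappa=\kappa(\GG,S)\geq1$ such that, for every $m\geq1$, at most $\kappa^m$ islands $K$ satisfy $\abs{\partial K}=m$.
\end{observation}

\section{Lattice gases and reflection}\label{sec:gases}

It will be useful to let the gate depend on the site. Given gates $(\pi_v)_{v\in\GG}$, we set
\[
\varphi(x)_g(s)\isdef\pi_{gs}(x_{gs})(s^{-1})\qquad\text{and}\qquad\rho_v\isdef\rho(\pi_v).
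\]
We identify $A^\GG$ with $Q^E$ by placing the symbol $x_g(s)$ on the edge $(gs,g)$. Then the symbols of $\varphi(x)$ on $\Out(v)$ are obtained by applying $\pi_v$ to the symbols of $x$ on $\In(v)$. Each of the families $\{\In(v)\}_v$ and $\{\Out(v)\}_v$ partitions $E$, so $\varphi$ is a bijection that preserves $\mu$.

\subsection{The transfer operator}

For $B\subseteq E$, let $L^2(B)$ be the space of functions in $L^2(\mu)$ that depend only on the symbols on $B$. For an edge $b$, let $\av_b$ be the operator that averages over the symbol on $b$. These operators are commuting orthogonal projections. For $B\Subset E$, set
\[
P_B\isdef\prod_{b\in B}(I-\av_b)\prod_{b\notin B}\av_b.
\]
The projections $P_B$ are mutually orthogonal and add up to the identity. This is the Hoeffding (or Efron--Stein) decomposition. Note that $P_\varnothing$ is the projection onto the constants. We also set
\[
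\Rin_v\isdef I-\prod_{b\in\In(v)}\av_b=\sum_{B\cap\In(v)\neq\varnothing}P_B,
\]
and define $\Rout_v$ in the same way using $\Out(v)$.

The \Emph{transfer operator} is the unitary operator $Wf\isdef f\circ\varphi^{-1}$. It is the tensor product of unitary operators $W_v\colon L^2(\In(v))\to L^2(\Out(v))$, each of which fixes the constants. Together with the definition of $\rho$, this gives the only properties of the gates that we will need.

\begin{observation}\label{obs:gate}
Let $v$ and $w$ be neighbouring sites.
\begin{enumerate}[label={\textup{(\roman*)}},nosep]
\item We have $\Rout_vW=W\Rin_v$.
\item The operator $\av_{(v,w)}W_v\av_{(w,v)}$ fixes the constants. It maps functions of mean zero to functions of mean zero, and its norm on them is at most $\rho_v$. In particular, $\norm{\av_{(v,w)}W\av_{(w,v)}\Rin_v}\leq\rho_v$.
\end{enumerate}
\end{observation}

\subsection{Random gates}

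The next lemma is a case of the well-known fact that random regular graphs are expanders. We include a short proof by the trace method (cf.~\cite{BroderShamir}).

\begin{lemma}[Random gates reflect little]\label{lem:random}
If $\pi$ is a uniformly random permutation of $Q^S$, then $\EE[\rho(\pi)^{2\Delta}]=O(1/q)$, where the implied constant depends only on $\Delta$.
\end{lemma}

\begin{proof}
Fix $s\in S$. The fibres of the map $a\mapsto a_{S\setminus\{s\}}$ divide $Q^S$ into $n\isdef q^{\Delta-1}$ \emph{lines} of size $q$. Let $P$ and $P'$ be the orthogonal projections of $L^2(Q^S)$ onto the functions of the line of $a$ and the functions of the line of $\pi(a)$, respectively. The positive semi-definite operator $PP'P$ fixes the constants and has norm $\rho_s(\pi)^2$ on their orthogonal complement. Hence
\[
1+\rho_s(\pi)^{2\Delta}\leq\tr\big((PP')^\Delta\big).
\]
Consider the bipartite multigraph with a copy of the set of lines on each side, in which every $a\in Q^S$ is an edge from the line of $a$ on the left to the line of $\pi(a)$ on the right. The above trace is $q^{-2\Delta}$ times the number of closed walks of length $2\Delta$ that start on the left.

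We sort these walks by their \emph{shape}, that is, by the pattern of coincidences among their vertices and edges. The number of shapes is bounded in terms of $\Delta$. To realize a shape with $i$ distinct vertices and $j$ distinct edges, we choose $i$ lines and, for each edge, a point in each of its two lines. This prescribes $j$ values of $\pi$. For large $q$, the contribution of the shape to the expected trace is thus at most
\[
q^{-2\Delta}\,\frac{n^i\,q^{2j}}{nq(nq-1)\cdots(nq-j+1)}=\big(1+O(1/q)\big)\,n^{i-j}q^{j-2\Delta}.
\]
By connectedness, $i\leq j+1$. If $i=j+1$, the walk traces a tree and uses every edge at least twice, so $j\leq\Delta$ and $n^{i-j}q^{j-2\Delta}\leq1/q$. If $i\leq j$, the same bound holds unless $i=j=2\Delta$. Exactly one shape has $i=j=2\Delta$. The expected trace is therefore at most $1+O(1/q)$, and we conclude by summing over $s$.
\end{proof}

\subsection{Finite regions in a heat bath}

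For $\Lambda\Subset\GG$, the \Emph{heat bath chain} on $A^\Lambda$ is the Markov chain with the following step: fill the sites outside $\Lambda$ with fresh uniformly random symbols, apply $\varphi$, and restrict the result to $\Lambda$. The uniform distribution is stationary. Densities with respect to it evolve under the operator
\[
W_\Lambda\isdef\Big(\prod_{b\notin\In(\Lambda)}\av_b\Big)W\qquad\text{on }L^2(\In(\Lambda)).
\]
The noise from the boundary penetrates this chain one site at a time. Inductions of a similar kind appear in the study of the relaxation of spin networks~\cite{BG}.

\begin{lemma}[Dissipation]\label{lem:dissipation}
Suppose that $u\in\Lambda$ is joined to $\GG\setminus\Lambda$ by a path whose sites $v$ all have $\rho_v<1$. Then $\Rin_uW_\Lambda^tf\to0$ for every $f\in L^2(\In(\Lambda))$. In particular, if $\rho_v<1$ for all $v$, then $W_\Lambda^t\to P_\varnothing$, that is, the heat bath chain is irreducible and aperiodic.
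\end{lemma}

\begin{proof}
Let $f_t\isdef W_\Lambda^tf$. Since $f_{t+1}$ is an orthogonal projection of $Wf_t$, the norms $\norm{f_t}$ are non-increasing and
\[
\norm{Wf_t-f_{t+1}}^2=\norm{f_t}^2-\norm{f_{t+1}}^2\longrightarrow0.
\]
For $w\notin\Lambda$ we have $\Rin_wf_t=0$. By induction along the path, it suffices to show that if $\Rin_wf_t\to0$ and $v$ is a neighbour of $w$ with $\rho_v<1$, then $\Rin_vf_t\to0$.

As $(w,v)\in\Out(w)$ and $(v,w)\in\In(w)$, we have
\begin{align*}
\norm{(I-\av_{(w,v)})f_t}&\leq\norm{\Rout_wWf_{t-1}}+o(1)=\norm{\Rin_wf_{t-1}}+o(1)=o(1),\\
\norm{(I-\av_{(v,w)})Wf_t}&\leq\norm{\Rin_wf_{t+1}}+o(1)=o(1).
\end{align*}
Let $h_t\isdef\Rin_vf_t$, so that $Wh_t=\Rout_vWf_t$. Since all our projections commute, the two left-hand sides still tend to zero when $f_t$ is replaced by $h_t$. Therefore, by Observation~\ref{obs:gate},
\[
\norm{h_t}=\norm{Wh_t}=\norm{\av_{(v,w)}W\av_{(w,v)}h_t}+o(1)\leq\rho_v\norm{h_t}+o(1),
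\]
and $h_t\to0$. The last assertion follows from the inequality $\norm{f_t-P_\varnothing f}^2\leq\sum_{v\in\Lambda}\norm{\Rin_vf_t}^2$.
\end{proof}

\section{Mixing}\label{sec:mixing}

We show that the correlations of the deterministic system are close to those of a heat bath chain, with an error that does not grow with time.

\subsection{Histories and amplitudes}

An \Emph{experiment} $\mathbf f$ on $F\Subset\GG$ consists of a duration $n\geq0$, a set of times $T\subseteq\{0,\ldots,n\}$, and observables $f_0,\ldots,f_n$ on $F$ such that $\norm{f_t}_\infty\leq1$ for all $t$, and $f_t=\one$ for $t\notin T$. The points of $F\times T$ are said to be \Emph{observed}. Let $M_t$ be the operator of multiplication by $f_t$. It is a contraction, and if $(v,t)$ is not observed, then it commutes with $\av_b$ for every $b\in\In(v)$. The \Emph{value} of the experiment is
\begin{equation}\label{eq:value}
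\val(\mathbf f)\isdef\langle WM_n\cdots WM_1WM_0\one,\one\rangle=\int\prod_{t=0}^nf_t\circ\varphi^t\dd\mu.
\end{equation}

For a sequence $\beta=(B_0,\ldots,B_{n+1})$ of finite sets of edges with $B_0=B_{n+1}=\varnothing$, we define the \Emph{amplitude}
\[
\amp(\beta)\isdef\langle P_{B_{n+1}}WM_nP_{B_n}\cdots P_{B_1}WM_0P_{B_0}\one,\one\rangle.
\]
By Observation~\ref{obs:gate}(i), the amplitude vanishes unless
\begin{equation}\label{eq:conservation}
B_t\cap\In(v)\neq\varnothing\iff B_{t+1}\cap\Out(v)\neq\varnothing
\qquad\text{for all unobserved $(v,t)$ with $0\leq t\leq n$.}
\end{equation}

\begin{definition}[History]
A \Emph{history} is a sequence $\beta$ as above that satisfies~\eqref{eq:conservation}. It is \Emph{unbroken} if $B_1,\ldots,B_n$ are all non-empty. A point $(v,t)\in\GG\times\ZZ$ is \Emph{active} in $\beta$ if $0\leq t\leq n$ and at least one of the sets $B_t\cap\In(v)$ and $B_{t+1}\cap\Out(v)$ is non-empty. The history \Emph{hits} a subset of $\GG\times\ZZ$ if that subset contains an active point, and \Emph{avoids} it otherwise.
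\end{definition}

\begin{observation}\label{obs:thread}
If $(v,t)$ is active and not observed, then some neighbour of $v$ is active at time $t-1$, and some neighbour of $v$ is active at time $t+1$.
\end{observation}

\noindent Going backwards in time, we see that every site that is ever active is joined to $F$ by a path of such sites of length at most $n$. In particular, there are finitely many histories. For a set $\mathscr C$ of histories we write $\amp(\mathscr C)\isdef\sum_{\beta\in\mathscr C}\amp(\beta)$. The amplitude of the set of all histories is $\val(\mathbf f)$.

A \Emph{window} at a site $v$ is a set of the form $\{v\}\times J$ with $J\subseteq\ZZ$. It is \Emph{shielded} by a set $Z\subseteq\GG\times\ZZ$ if it contains no observed point and $v$ has a neighbour $w$ such that $(w,t-1)$ and $(w,t+1)$ belong to $Z$ for every $t\in J$. The following is our main estimate. Note that the bound does not depend on the lengths of the windows.

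\begin{lemma}[Cost of reflection]\label{lem:key}
Let $Z\subseteq\GG\times\ZZ$, and let $\{v_i\}\times J_i$, for $1\leq i\leq k$, be windows. Suppose that the first $m$ of them are pairwise disjoint and shielded by $Z$. Let $\mathscr C$ be the set of histories that avoid $Z$ and hit all $k$ windows. Then
\[
\abs{\amp(\mathscr C)}\leq2^k\prod_{i=1}^m\rho_{v_i}.
\]
The same bound holds for the set of unbroken histories in $\mathscr C$.
\end{lemma}

\begin{proof}
For $i>m$, write the indicator of hitting the $i$th window as $1$ minus the indicator of avoiding it. This expresses $\amp(\mathscr C)$ as a signed sum of $2^{k-m}$ amplitudes of the same kind, with only the first $m$ windows and with $Z$ replaced by sets containing it. Enlarging $Z$ preserves shielding, so we may assume that $k=m$.

For $1\leq t\leq n$, let $\Pi_t$ be the sum of $P_B$ over all $B\Subset E$ that contain no edge $(u,u')$ with $(u,t-1)\in Z$ or $(u',t)\in Z$. In the unbroken case, omit $B=\varnothing$ from this sum. Let $\Pi_0=\Pi_{n+1}\isdef P_\varnothing$. For $z\in\CC^m$, define
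\[
N_t(z)\isdef\prod_{i:\,t\in J_i}\big(I-\Rin_{v_i}+z_i\Rin_{v_i}\big)
\qquad\text{and}\qquad
V_t(z)\isdef\Pi_{t+1}WN_t(z)M_t\Pi_t.
\]
The windows contain no observed point, so by~\eqref{eq:conservation},
\[
p(z)\isdef\langle V_n(z)\cdots V_0(z)\one,\one\rangle=\sum_\beta\amp(\beta)\prod_{i=1}^mz_i^{\,\nu_i(\beta)}.
\]
Here $\beta$ ranges over the (unbroken) histories that avoid $Z$, and $\nu_i(\beta)$ is the number of active points in the $i$th window.

Choose numbers $r_i\in(0,1]$ with $r_i\geq\rho_{v_i}$. We claim that
\begin{equation}\label{eq:polydisc}
\abs{p(z)}\leq1\qquad\text{whenever $\abs{z_i}\leq1/r_i$ for all $i$.}
\end{equation}
Let $w_i$ be a neighbour of $v_i$ as in the definition of shielding, and fix $t\in\{0,\ldots,n\}$. If $t\in J_i$, then $\Pi_t=\av_{(w_i,v_i)}\Pi_t$ and $\Pi_{t+1}=\Pi_{t+1}\av_{(v_i,w_i)}$, and $M_t$ commutes with $\av_{(w_i,v_i)}$. Hence
\[
V_t(z)=\Pi_{t+1}\bigg[\Big(\prod_{i:\,t\in J_i}\av_{(v_i,w_i)}\Big)WN_t(z)\Big(\prod_{i:\,t\in J_i}\av_{(w_i,v_i)}\Big)\bigg]M_t\Pi_t.
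\]
The operator in square brackets is a tensor product over the sites. Since the windows are disjoint, the sites $v_i$ with $t\in J_i$ are distinct. By Observation~\ref{obs:gate}(ii), the factor at such a site is the orthogonal sum of the identity on the constants and an operator of norm at most $\abs{z_i}\rho_{v_i}\leq1$. All other factors are unitary. Thus $V_t(z)$ is a contraction, which proves~\eqref{eq:polydisc}.

For a polynomial $h$, let $D_ih\isdef h|_{z_i=1}-h|_{z_i=0}$. If $\abs{h}\leq c$ on the polydisc in~\eqref{eq:polydisc}, then $h-h|_{z_i=0}$ is bounded by $2c$ and vanishes at $z_i=0$. The Schwarz lemma in the variable $z_i$ gives $\abs{D_ih}\leq2r_ic$ on the polydisc. On the other hand, $D_i$ sends $z_i^\nu$ to $1$ if $\nu\geq1$, and to $0$ if $\nu=0$. Therefore
\[
\abs{\amp(\mathscr C)}=\abs{D_1\cdots D_mp}\leq\prod_{i=1}^m2r_i,
\]
and it remains to let $r_i$ tend to $\rho_{v_i}$.
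\end{proof}

\subsection{Connection with percolation}

For islands $F\subseteq K$, let
\[
\omega_F(K)\isdef\prod_{v\in\partial K\setminus F}2\rho_v.
\]
We say that the gates satisfy the \Emph{Peierls condition} if $\sum_{K\supseteq F}\omega_F(K)<\infty$ for every island $F$, where the sum is over islands.

\begin{observation}\label{obs:peierls}
Suppose that $\GG$ is not virtually cyclic, and let $\rho_0\isdef1/(4\kappa)$, with $\kappa$ as in Observation~\ref{obs:islands}. The Peierls condition holds if $\rho_v\leq\rho_0$ for all $v$. It holds almost surely if the gates are independent and $\EE\rho_v\leq\rho_0$ for all $v$.
\end{observation}

\noindent Indeed, the (expected) sum is at most $(2\rho_0)^{-\abs{F}}\sum_{m\geq1}(2\kappa\rho_0)^m<\infty$, and there are countably many islands $F$.

For an experiment $\mathbf f$ on $F\subseteq\Lambda$, let
\[
\val_\Lambda(\mathbf f)\isdef\langle W_\Lambda M_n\cdots W_\Lambda M_0\one,\one\rangle=\EE\prod_{t=0}^nf_t(X_t),
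\]
where $(X_t)$ is the heat bath chain on $A^\Lambda$ started from the uniform distribution.

\begin{proposition}[Approximation uniformly in time]\label{prop:approx}
Let $F\subseteq\Lambda$ be islands. For every experiment $\mathbf f$ on $F$, of any duration,
\[
\abs{\val(\mathbf f)-\val_\Lambda(\mathbf f)}\leq\delta_F(\Lambda)\isdef\sum_{K\supseteq F,\ K\not\subseteq\Lambda}\omega_F(K).
\]
Under the Peierls condition, $\delta_F(\Lambda)\to0$ as $\Lambda\uparrow\GG$.
\end{proposition}

\begin{proof}
For a history $\beta$, let $\Omega(\beta)$ be the union of $F$ and the set of sites that are ever active. It is connected by Observation~\ref{obs:thread}, so its hull $K(\beta)$ is an island.

Let $K\supseteq F$ be an island. We claim that $K(\beta)=K$ if and only if $\partial K\subseteq\Omega(\beta)\subseteq K$. Suppose first that $K(\beta)=K$. A site of $\partial K$ is adjacent to an infinite component of $\GG\setminus\Omega(\beta)$ without belonging to it, and hence lies in $\Omega(\beta)$. Conversely, suppose that the two inclusions hold. Then every site outside $K$ lies in an infinite component of $\GG\setminus\Omega(\beta)$, whereas the component of a site of $K\setminus\Omega(\beta)$ cannot leave $K$. This proves the claim.

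Thus $K(\beta)=K$ if and only if $\beta$ avoids $Z\isdef(\GG\setminus K)\times\ZZ$ and hits $\{v\}\times\ZZ$ for each $v\in\partial K\setminus F$. These windows are disjoint and shielded by $Z$, so Lemma~\ref{lem:key} gives
\begin{equation}\label{eq:island}
\abs[\big]{\amp\big(\{\beta:K(\beta)=K\}\big)}\leq\omega_F(K).
\end{equation}

Next, $W_\Lambda=\sum_{B\subseteq\In(\Lambda)}P_BW$, so $\val_\Lambda(\mathbf f)$ is the amplitude of the set of histories with $B_t\subseteq\In(\Lambda)$ for all $t$. By~\eqref{eq:conservation}, this condition means that no site outside $\Lambda$ is ever active. As $\Lambda$ is an island, it is equivalent to $K(\beta)\subseteq\Lambda$. The stated bound follows by summing~\eqref{eq:island} over $K\not\subseteq\Lambda$. Under the Peierls condition, $\delta_F(\Lambda)$ is the tail of a convergent series.
\end{proof}

\subsection{Proof of the mixing theorem}

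\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Let $\rho_0$ be as in Observation~\ref{obs:peierls}. The assertion about the proportion of gates follows from Lemma~\ref{lem:random} and Markov's inequality. Suppose that $\rho(\pi)\leq\rho_0$. Then the Peierls condition holds, and by Lemma~\ref{lem:dissipation} every heat bath chain is irreducible and aperiodic.

Let $f_1,\ldots,f_k$ be observables on an island $F$, bounded by $1$. For a fixed island $\Lambda\supseteq F$, the expectation $\EE\prod_if_i(X_{t_i})$ tends to $\prod_i\int f_i\dd\mu$ as the gaps between the times tend to infinity. By Proposition~\ref{prop:approx},
\[
\limsup\,\abs[\Big]{\int\prod_if_i\circ\varphi^{t_i}\dd\mu-\prod_i\int f_i\dd\mu}\leq\delta_F(\Lambda).
\]
Letting $\Lambda\uparrow\GG$ shows that $\varphi$ is mixing of all orders.

Now let $f$ be a real observable on $F$ of mean zero, and let $\chi_n$ be the characteristic function of $n^{-1/2}\sum_{t<n}f\circ\varphi^t$. Then $\chi_n(\theta)$ is the value of an experiment whose observables all equal $\exp(\mathrm i\theta f/\sqrt n)$. By Proposition~\ref{prop:approx} and the central limit theorem for finite irreducible Markov chains, there is a $\sigma_\Lambda\geq0$ such that
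\[
\limsup_{n\to\infty}\,\abs[\big]{\chi_n(\theta)-\exp(-\sigma_\Lambda^2\theta^2/2)}\leq\delta_F(\Lambda)\qquad\text{for every real $\theta$.}
\]
Hence the functions $\exp(-\sigma_\Lambda^2\theta^2/2)$ are uniformly Cauchy as $\Lambda\uparrow\GG$. Their limit is continuous at $0$, so $\sigma_\Lambda$ converges to a finite number $\sigma$. We conclude that $\chi_n(\theta)\to\exp(-\sigma^2\theta^2/2)$ for every $\theta$.
\end{proof}

\section{Exponential mixing and the Kolmogorov property}\label{sec:exponential}

To get exponential decay, we must find a number of reflections proportional to the duration of the experiment. Cutting time into blocks does not work directly, because a support that expands throughout a block need not be reflected in it. We will instead use windows that grow with the distance from an active point.

\subsection{Contours in a cone}

Let $H$ be the quadrant $\NN^2$, rooted at the origin, or the rooted binary tree. The \Emph{height} $h(v)$ of a site is its distance from the root in $H$. A \Emph{child} of $v$ is a neighbour in $H$ of height $h(v)+1$. A set $\Omega\subseteq H$ \Emph{matches} a pair $(Y,N)$ of subsets of $H$ if $Y\subseteq\Omega$ and $N\cap\Omega=\varnothing$. The next lemma is a form of the usual contour count in oriented percolation.

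\begin{lemma}[Contours]\label{lem:contours}
There is a family of pairs $(Y,N)$, called \Emph{contours}, each with an integer \Emph{length} $\ell\geq1$, such that:
\begin{enumerate}[label={\textup{(\roman*)}},nosep]
\item every finite subset of $H$ that contains the root matches exactly one contour;
\item there are at most $4^\ell$ contours of length $\ell$;
\item $Y$ contains the root, $\abs{Y}\leq4\ell$, and all sites of $Y$ have height at most $\ell$;
\item at least $\ell/4$ sites of $Y$ have a child in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the tree, let $Y$ range over the finite subtrees containing the root, let $\ell\isdef\abs{Y}$, and let $N$ be the set of children of sites of $Y$ that are not in $Y$. A set matches $(Y,N)$ exactly when $Y$ is the component of the root in that set. Property~(ii) is the standard bound on the Catalan numbers, (iii) is clear, and (iv) follows from $\abs{N}=\ell+1$.

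In the quadrant, let $\Omega\Subset\NN^2$ contain the origin, and consider the closed unit squares centered at the points of $\ZZ^2$. Orient each side that separates a square of $\Omega$ from a square of $\ZZ^2\setminus\Omega$ so that $\Omega$ is on its left. In the resulting directed graph, every vertex has equal in-degree and out-degree. Let $\gamma$ be the connected component of the corner $(-\frac12,-\frac12)$, and let $\ell$ be its number of edges. Then $\gamma$ is traced by a closed lattice walk from that corner which uses each edge once, so there are at most $4^\ell$ possibilities for $\gamma$.

Among the sites of $\NN^2$ whose squares touch $\gamma$, let $Y$ consist of those in $\Omega$, and $N$ of the others. At each vertex of $\gamma$, the incident directed edges determine which of the four surrounding squares belong to $\Omega$, and conversely. Hence $\gamma$ determines $(Y,N)$, and a finite subset of $\NN^2$ containing the origin matches $(Y,N)$ if and only if it gives rise to $\gamma$. This proves (i) and~(ii). Property~(iii) holds because $\gamma$ has at most $\ell$ vertices, all within $\ell/2$ steps of the corner. Finally, the walk is closed, so exactly half of its steps go up or to the left. Each such step separates a site of $Y$ from a child in $N$, and every site has two children. This proves~(iv).
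\end{proof}

\begin{remark}[Groups with cones]\label{rem:cones}
Suppose that a finitely generated group contains the direct product of two infinite finitely generated groups. The product of two self-avoiding rays, one in each factor, is a quadrant in a suitable Cayley graph. This applies to $\ZZ^d$ for $d\geq2$ and to the first Grigorchuk group. On a finitely generated nonamenable group, there is a two-to-one surjection that moves points by a bounded distance~\cite[Theorem~4.9.2]{CC2010}. The iterated preimages of a non-periodic point of this map form a binary tree in a suitable Cayley graph.
\end{remark}

\subsection{Unbroken histories}

For the rest of this section, $H$ is a cone in $\cayley(\GG,S)$. After a translation, its root is $e$. We set
\[
\rho_1\isdef\big(2^8(\Delta+1)^3\big)^{-24}.
\]

\begin{proposition}[Long histories are costly]\label{prop:unbroken}
Suppose that $\rho_v\leq\rho_1$ for all $v$, and let $F$ be the ball of radius $r$ around $e$. There is a constant $C=C(\Delta,F)\geq1$ such that, for every experiment on $F$ with duration $n\geq1$ and with $\abs{T}=k$, the set $\mathscr U$ of unbroken histories satisfies
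\[
\abs{\amp(\mathscr U)}\leq C^k\,2^{-n}.
\]
\end{proposition}

\begin{proof}
For $u\in\GG$, $t\in\ZZ$ and $v\in H$, define the window
\[
\mathsf w(u,t,v)\isdef\{uv\}\times\{t-h(v),\ldots,t+h(v)\}.
\]
Let $\beta$ be an unbroken history. It has an active site at each of the times $0,\ldots,n$. If $(u,t)$ is active, then
\[
\Omega(u,t)\isdef\{v\in H:\beta\text{ hits }\mathsf w(u,t,v)\}
\]
is finite and contains the root. For each $u\in\GG$, fix an enumeration of $\GG$ in order of non-decreasing distance from $u$.

We explore $\beta$ as follows. Start with $t_0\isdef0$ and $u_{-1}\isdef e$. As long as $t_i\leq n$, let $u_i$ be the first site active at time $t_i$ in the enumeration associated to $u_{i-1}$. Let $(Y_i,N_i)$ be the contour matched by $\Omega(u_i,t_i)$, let $\ell_i$ be its length, and set $t_{i+1}\isdef t_i+\ell_i$. Let $m$ be the first index with $t_m>n$. We call $(u_i,Y_i,N_i)_{0\leq i<m}$ the \emph{record} of $\beta$, and $L\isdef t_m=\sum_i\ell_i$ its \emph{size}. We will bound the amplitude of each record, and then count the records.

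\smallskip\noindent\emph{The amplitude of a record.}
Fix a record of size $L$. Let $Z$ be the union, over all $i$, of the windows $\mathsf w(u_i,t_i,w)$ with $w\in N_i$ and of the points $(u,t_i)$ such that $u$ precedes $u_i$ in the enumeration associated to $u_{i-1}$. By Lemma~\ref{lem:contours}(i) and~(iii), an unbroken history has the given record if and only if it avoids $Z$ and hits all the windows $\mathsf w(u_i,t_i,v)$ with $v\in Y_i$. There are at most $4L$ such windows.

The real intervals $[t_i-\ell_i,t_i+\ell_i]$ cover $[0,L]$. By the Vitali covering lemma, there is a set $\mathcal I$ of indices whose intervals are pairwise disjoint and satisfy $\sum_{i\in\mathcal I}6\ell_i\geq L$. Consider the windows $\mathsf w(u_i,t_i,v)$ in which $i\in\mathcal I$ and $v\in Y_i$ has a child in $N_i$. By Lemma~\ref{lem:contours}(iii) and~(iv), they are pairwise disjoint and there are at least $L/24$ of them. At most $k\abs{F}$ of them contain an observed point. All the others are shielded by $Z$, because the window of a child extends one step further in both directions of time. By Lemma~\ref{lem:key}, the amplitude of the set of unbroken histories with the given record has modulus at most
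\begin{equation}\label{eq:record}
2^{4L}\rho_1^{\,L/24-k\abs{F}}.
\end{equation}

\smallskip\noindent\emph{The number of records.}
Let $d_i\isdef\abs{u_{i-1}^{-1}u_i}$. We claim that the record of every unbroken history satisfies
\begin{equation}\label{eq:jumps}
\sum_{i=0}^{m-1}d_i\leq2L+2rk.
\end{equation}
Call an index $i$ \emph{special} if $[t_i,t_{i+1})$ meets $T$ and $\abs{u_i}\leq r+\ell_i$. There are at most $k$ special indices. Suppose that $i$ is not special, and follow active neighbours forward in time from $(u_i,t_i)$ using Observation~\ref{obs:thread}. We cannot meet an observed point before time $t_{i+1}$, so some site within distance $\ell_i$ of $u_i$ is active at time $t_{i+1}$. Therefore $i<m-1$ and $d_{i+1}\leq\ell_i$. In particular, $m-1$ is special.

If $i<m-1$ is special and $j$ is the next special index, then
\[
d_{i+1}\leq\abs{u_i}+\abs{u_{i+1}}\leq\abs{u_i}+(d_{i+2}+\cdots+d_j)+\abs{u_j}\leq2r+\ell_i+(\ell_{i+1}+\cdots+\ell_j).
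\]
Finally, $d_0\leq r$, since a point active at time $0$ must be observed. Adding up these bounds gives~\eqref{eq:jumps}.

For a record of size $L$, there are at most $2^L$ choices for the sequence of lengths, and then at most $4^L$ choices for the contours. To encode the sites, write geodesic words for the elements $u_{i-1}^{-1}u_i$, each followed by a separator, and pad with further separators. By~\eqref{eq:jumps}, words of length $3L+2rk$ over $\Delta+1$ letters suffice. So there are at most $8^L(\Delta+1)^{3L+2rk}$ records of size $L$.

\smallskip
Combining this count with~\eqref{eq:record}, we obtain
\[
\abs{\amp(\mathscr U)}\leq\Big((\Delta+1)^{2r}\rho_1^{-\abs{F}}\Big)^k\sum_{L>n}\Big(2^7(\Delta+1)^3\rho_1^{1/24}\Big)^L=C^k\,2^{-n},
\]
where $C\isdef(\Delta+1)^{2r}\rho_1^{-\abs{F}}$.
\end{proof}

\subsection{Proof of the Kolmogorov property}

We pass from correlations to entropy through a concentration inequality. Links between concentration and strong ergodic properties go back to Marton and Shields~\cite{MS}.

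\begin{lemma}[Concentration]\label{lem:concentration}
Suppose that $\rho_v\leq\rho_1$ for all $v$. Let $f$ be a real local observable of mean zero with $\norm{f}_\infty\leq1$, and let $0<\delta\leq1$. There is an integer $p\geq1$ such that, for all $N\geq1$ and all $a_1,\ldots,a_N\in[-1,1]$,
\[
\mu\Big(\sum_{j=1}^Na_j\,f\circ\varphi^{pj}\geq\delta N\Big)\leq\exp(-\delta^2N/8).
\]
\end{lemma}

\begin{proof}
Let $F$ be a ball on which $f$ is an observable, and let $C$ be as in Proposition~\ref{prop:unbroken}. Choose $p$ so large that
\[
\eta\isdef\sum_{s\geq1}2^sC^{s+1}2^{-ps}\leq\delta^2/8.
\]
Let $g_j\isdef\frac\delta2a_jf$ and $\Psi\isdef\prod_{j=1}^N(1+g_j\circ\varphi^{pj})$. Then $\int\Psi\dd\mu$ is the sum, over all $J\subseteq\{1,\ldots,N\}$, of $\int\prod_{j\in J}g_j\circ\varphi^{pj}\dd\mu$. Write each of these integrals in the operator form~\eqref{eq:value}, and insert $I=P_\varnothing+(I-P_\varnothing)$ between consecutive elements of $J$. Since $P_\varnothing$ has rank one and commutes with $W$, we get a sum over the partitions of $J$ into blocks of successive elements, and each term is a product over the blocks.

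A block $\{j\}$ contributes $\int g_j\dd\mu=0$. A block with least element $j$ and greatest element $j+s$, where $s\geq1$, contributes the amplitude of the unbroken histories in an experiment of duration $ps$ with $\abs{T}\leq s+1$. This has modulus at most $C^{s+1}2^{-ps}$, and there are at most $2^s$ such blocks for given $j$ and $s$. Different blocks of a partition have different least elements, so
\[
\int\Psi\dd\mu\leq(1+\eta)^N\leq\exp(\delta^2N/8).
\]
The function $\Psi$ is positive. Since $1+y\geq\exp(y-y^2)$ for $\abs{y}\leq1/2$, it is at least $\exp(\delta^2N/2-\delta^2N/4)$ on the event in the statement. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
The assertion about the proportion of gates again follows from Lemma~\ref{lem:random}. For the decay of correlations, we may assume that $F$ is a ball and that $f$ and $f'$ are bounded by $1$. Consider the experiment $(f,\one,\ldots,\one,f')$ with $T=\{0,n\}$. By~\eqref{eq:conservation}, the only history that is not unbroken is the one in which all the sets are empty, and its amplitude is $\int f\dd\mu\int f'\dd\mu$. Proposition~\ref{prop:unbroken} thus gives the desired bound with $C_F=C^2$. In particular, $\varphi$ is mixing, so all its positive powers are ergodic.

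Suppose, for a contradiction, that a partition $\{D,D^{\mathsf c}\}$ with $0<\mu(D)<1$ has zero entropy. Let $g\isdef\one_D-\mu(D)$, and let $f$ be the conditional expectation of $g$ given $x_F$, where $F\Subset\GG$ is large enough that $f\neq0$. Then $f$ has mean zero, $\norm{f}_\infty\leq1$, and $2\delta\isdef\int fg\dd\mu=\int f^2\dd\mu>0$. Let $p$ be given by Lemma~\ref{lem:concentration}. By the ergodic theorem for $\varphi^p$, the measure of
\[
\mathcal E_N\isdef\Big\{x:\sum_{j=1}^Ng\big(\varphi^{pj}(x)\big)f\big(\varphi^{pj}(x)\big)\geq\delta N\Big\}
\]
tends to $1$.

Call $\big(g(\varphi^{pj}(x))\big)_{j=1}^N$ the \emph{name} of $x$. By assumption, the Shannon entropy of the name is $o(N)$. By Markov's inequality, the names of probability less than $\exp(-\delta^2N/16)$ have total probability $o(1)$. There are at most $\exp(\delta^2N/16)$ other names. Applying Lemma~\ref{lem:concentration} with each of them as the sequence $(a_j)$, we find that
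\[
\mu(\mathcal E_N)\leq o(1)+\exp(\delta^2N/16)\exp(-\delta^2N/8)\longrightarrow0.
\]
This contradiction proves the Kolmogorov property.
\end{proof}

\section{Mixing and sensitivity on countable groups}\label{sec:countable}

A CA on a subgroup $\GG'$ of $\GG$ extends to $\GG$ by using the same local rule. The extension acts independently on the left cosets of $\GG'$, so it is a direct product of copies of the original CA. Hence reversibility passes to the extension. So does mixing of all orders, as one sees by testing it on cylinders. Furthermore, the extension is sensitive (respectively, equicontinuous) with respect to the uniform measure if and only if the original CA is~\cite[Lemma~5.1]{BGT}.

\begin{lemma}[Decay of correlations and stability sets]\label{lem:atoms}
Let $\varphi\colon A^\GG\to A^\GG$ be measurable. Suppose that $\int g\cdot(f\circ\varphi^t)\dd\mu\to0$ for every observable $f$ on $\{e\}$ of mean zero and every local observable $g$. Then $\mu\big(C(x,\{e\},\varphi)\big)=0$ for every $x$.
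\end{lemma}

\begin{proof}
Identify $A$ with the set of $\abs{A}$th roots of unity, and let $f(x)\isdef x_e$. By approximation in $L^1$, the convergence also holds when $g$ is the indicator of $C(x,\{e\},\varphi)$. On this set, $f\circ\varphi^t$ is a constant of modulus $1$. So the modulus of the integral equals the measure of the set, for every $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
(i)$\Rightarrow$(ii). Let $\GG'$ be an infinite finitely generated subgroup. If $\GG'$ is not virtually cyclic, we extend a lattice gas given by Theorem~\ref{thm:mixing}. Otherwise $\GG$ contains a copy of $\ZZ$, and we extend the shift map of $\{0,1\}^\ZZ$.

(ii)$\Rightarrow$(iii) follows from Lemma~\ref{lem:atoms}, and (iii)$\Rightarrow$(iv) holds because null sets have empty interior.

(iv)$\Rightarrow$(i). If $\GG$ is locally finite, then every CA $\varphi$ on $\GG$ is the extension of a CA on a finite subgroup $\GG'$. The set $C(x,F,\varphi)$ then contains all configurations that agree with $x$ on the finite set $F\GG'$, so $\varphi$ is not sensitive.
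\end{proof}

For the second characterization, we store the gates in the configuration. The idea of using a frozen random environment in this way is taken from~\cite{BGT}.

\begin{proof}[Proof of Theorem~\ref{thm:reversible}]
By Theorem~\ref{thm:BGT}, there is no such CA on a locally virtually cyclic group. For the converse, the remarks on extensions allow us to assume that $\GG$ is finitely generated and not virtually cyclic. Fix $S$. By Theorem~\ref{thm:pc} and Lemma~\ref{lem:random}, we can choose $q$ so that a uniformly random gate satisfies $\EE\rho<\min(\rho_0,1-p_{\mathsf c})$.

Let $\Sigma$ be the set of all gates. For $\xi\in\Sigma^\GG$, let $\varphi_\xi$ be the map of Section~\ref{sec:gases} with gate $\xi_v$ at each site $v$. Then
\[
\psi(x,\xi)\isdef\big(\varphi_\xi(x),\xi\big)
\]
is a reversible CA on $(A\times\Sigma)^\GG$. Write the uniform Bernoulli measure on this space as $\mu\times\nu$.

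The identity gate sends each symbol back to the site it came from. If all the gates on $F\cup FS$ are the identity, then the orbit seen on $F$ is determined by the initial pattern on $F\cup FS$. Thus for every $F\Subset\GG$ some stability set contains a cylinder, and $\psi$ is not $(\mu\times\nu)$-sensitive.

Call $\xi$ \emph{good} if it satisfies the Peierls condition and $e$ lies on an infinite self-avoiding path of sites with $\rho_v<1$. Each site has $\rho_v<1$ with probability at least $1-\EE\rho>p_{\mathsf c}$. Together with Observation~\ref{obs:peierls}, this shows that the set of good $\xi$ has positive measure.

Fix a good $\xi$. Let $f$ be an observable on $\{e\}$ of mean zero and $g$ an observable on an island $F$, both bounded by $1$. Since $f=\Rin_ef$, Lemma~\ref{lem:dissipation} gives $\int f\cdot W_\Lambda^tg\dd\mu\to0$ for every island $\Lambda\supseteq F$. By Proposition~\ref{prop:approx}, $\int g\cdot(f\circ\varphi_\xi^t)\dd\mu\to0$. Let
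\[
\Theta(x,\xi)\isdef\big(\varphi_\xi^t(x)_e\big)_{t\geq0}.
\]
By Lemma~\ref{lem:atoms}, the distribution of $\Theta(\cdot,\xi)$ under $\mu$ has no atoms.

The distribution of $\Theta$ under $\mu\times\nu$ has at most countably many atoms. Hence, for every good $\xi$ and $\mu$-almost every $x$, the sequence $\Theta(x,\xi)$ is not one of them. Since $\Theta$ is constant on $C\big((x,\xi),\{e\},\psi\big)$, this stability set is null for all such $(x,\xi)$. These pairs form a set of positive measure, so $\psi$ is not $(\mu\times\nu)$-equicontinuous.
\end{proof}

\section{Quantum lattice gases}\label{sec:quantum}

Place a copy of the algebra of complex $q\times q$ matrices on each edge in $E$. Let $\mathfrak A$ be their infinite tensor product, and $\tau$ its normalized trace (the state at infinite temperature). A \Emph{quantum gate} is a unitary operator on $(\CC^q)^{\otimes S}$. Given quantum gates $(U_v)_{v\in\GG}$, we regard $W_v(X)\isdef U_vXU_v^*$ as a map from the algebra of $\In(v)$ to the algebra of $\Out(v)$. The tensor product of these maps is an automorphism $W$ of $\mathfrak A$. This is a time-periodic (or Floquet) circuit: the same gates are used at every step. Floquet circuits with Haar-random gates were studied in the limit $q\to\infty$ by Chan, De Luca and Chalker~\cite{CDC}. Here $q$ is large but fixed.

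We work in the Hilbert space $L^2(\tau)$, and let $\av_b$ be the normalized partial trace over the edge $b$. For a quantum gate $U$ and $s\in S$, let $\rho_s(U)$ be the norm of $X\mapsto\av_s\big(U\av_s(X)U^*\big)$ on the traceless matrices, and let $\rho(U)\isdef\max_s\rho_s(U)$. The proof of the next lemma uses a comparison with Gaussian matrices that is due to Pisier~\cite{Pisier}.

\begin{lemma}[Haar gates reflect little]\label{lem:haar}
If $U$ is Haar-distributed, then $\EE\rho(U)=O(\sqrt{\log q}/q)$, where the implied constant depends only on $\Delta$.
\end{lemma}

\begin{proof}
Fix $s$, and write $(\CC^q)^{\otimes S}=\CC^n\otimes\CC^q$, with the factor $s$ last. Let $N\isdef nq$. For $N\times N$ matrices $G,G'$ with $n\times n$ blocks $G_{ab},G'_{ab}$, define a map on $n\times n$ matrices by
\[
\Phi_{G,G'}(X)\isdef\frac1q\sum_{a,b=1}^qG_{ab}X(G'_{ab})^*.
\]
This is the normalized partial trace of $G(X\otimes I)(G')^*$. Let $\norm{\cdot}_0$ denote the operator norm on traceless matrices with respect to the Hilbert--Schmidt norm, so that $\rho_s(U)=\norm{\Phi_{U,U}}_0$.

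Let $G$ and $G'$ have independent complex Gaussian entries of mean zero and variance $1/N$. In the polar decomposition $G=U\abs{G}$, the factor $U$ is Haar-distributed and independent of $\abs{G}$. The map $X\mapsto\EE[\,\abs{G}X\abs{G}\,]$ fixes $I$ and commutes with unitary conjugations, so it acts on traceless matrices as a scalar $\chi$. Taking its trace gives $1+(N^2-1)\chi=\EE[(\tr\abs{G})^2]$. Since $\EE\tr\abs{G}^2=N$ and $\EE\tr\abs{G}^4=2N$, H\"older's inequality gives $\EE\tr\abs{G}\geq N/\sqrt2$, and so $\chi\geq1/3$.

On traceless matrices, $\EE[\Phi_{G,G}\mid U]=\chi\Phi_{U,U}$ and $\EE\Phi_{G',G'}=0$. By Jensen's inequality,
\[
\EE\rho_s(U)\leq3\,\EE\norm{\Phi_{G,G}-\Phi_{G',G'}}_0=3\,\EE\norm{\Phi_{G,G'}+\Phi_{G',G}}_0\leq6\,\EE\norm{\Phi_{G,G'}}_0.
\]
The equality holds because $(G+G',G-G')/\sqrt2$ has the same distribution as $(G,G')$.

The map $q\Phi_{G,G'}$ is represented by the $n^2\times n^2$ matrix $\Xi\isdef\sum_{a,b}G_{ab}\otimes\overline{G'_{ab}}$. Conditionally on $G'$, this matrix is centered Gaussian, and
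\[
\norm[\big]{\EE[\Xi\Xi^*\mid G']}=\frac1q\norm[\Big]{\sum_a\big(G'(G')^*\big)_{aa}}\leq\norm{G'}^2.
\]
The same bound holds for $\Xi^*\Xi$. A centered Gaussian $m\times m$ matrix for which these two norms are at most $\sigma^2$ has expected norm at most $\sigma\sqrt{2\log(2m)}$~\cite[Theorem~4.1.1]{Tropp}. As $\EE\norm{G'}$ is bounded by an absolute constant, we get $\EE\norm{\Xi}=O(\sqrt{\log q})$. Summing over $s$ proves the lemma.
\end{proof}

\begin{theorem}[Mixing of Floquet circuits]\label{thm:quantum}
Let $\GG$ be finitely generated and not virtually cyclic, and fix $S$. The convergence
\[
\tau\big(Y\,W^t(X)\big)\longrightarrow\tau(X)\tau(Y)\qquad\text{for all }X,Y\in\mathfrak A
\]
holds in each of the following cases:
\begin{enumerate}[label={\textup{(\roman*)}},nosep]
\item whenever $\rho(U_v)\leq\rho_0$ for all $v$;
\item almost surely, if $q$ is large enough and the gates are independent and Haar-distributed.
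\end{enumerate}
If the Cayley graph contains a cone and $\rho(U_v)\leq\rho_1$ for all $v$, then the error is $O(2^{-t})$ for local $X$ and $Y$.
\end{theorem}

\begin{proof}
In the definition of an experiment, take $f_t$ to be an element of the algebra of $\In(F)$ of operator norm at most $1$, let $M_t$ be left multiplication by $f_t$, and define $\val$ and $\val_\Lambda$ by their operator formulas. The $\av_b$ are again commuting orthogonal projections, $W$ is a tensor product that satisfies Observation~\ref{obs:gate}, and $M_t$ is a contraction that commutes with $\av_b$ whenever $b\in\In(v)$ and $(v,t)$ is not observed. Nothing else about the dynamics is used for the operator statements in Lemmas~\ref{lem:dissipation} and~\ref{lem:key} and Propositions~\ref{prop:approx} and~\ref{prop:unbroken}, so they remain valid.

The value of the experiment $(X,\one,\ldots,\one,Y)$ of duration $t$ is $\tau(Y\,W^t(X))$. Suppose that the Peierls condition holds and $\rho(U_v)<1$ for all $v$. Then Lemma~\ref{lem:dissipation} and Proposition~\ref{prop:approx} give the convergence for local $X$ and $Y$, and hence for all $X$ and $Y$ by density. This covers case~(i).

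In case~(ii), choose $q$ so large that $\EE\rho(U)\leq\rho_0$. The Peierls condition then holds almost surely by Observation~\ref{obs:peierls}. Moreover, $\rho_s(U)=1$ if and only if the determinant of $I-\Phi_{U,U}^*\Phi_{U,U}$ on the traceless matrices vanishes. This determinant is a real-analytic function on the unitary group, which is connected, and it is not identically zero because $\EE\rho(U)<1$. So almost surely $\rho(U_v)<1$ for all $v$.

The last assertion follows from Proposition~\ref{prop:unbroken}, as in the proof of Theorem~\ref{thm:K}.
\end{proof}

In these cases, the only eigenvectors of $W$ in $L^2(\tau)$ are the scalars. In particular, the circuit has none of the quasi-local integrals of motion that characterize many-body localization. Since $\rho$ is continuous, a circuit with $\sup_v\rho(U_v)<\rho_0$ remains mixing under all uniformly small perturbations of its gates. By Lemma~\ref{lem:haar}, this includes, with probability tending to $1$ as $q\to\infty$, the translation-invariant circuit built from a single Haar-random gate.

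\section{Further remarks and questions}\label{sec:remarks}

\subsection{One dimension}

On $\ZZ$ with its standard generators, infinitely many islands have just two boundary sites, so the Peierls condition fails as soon as $\rho(\pi)>0$. Our method gives no information on typical rules in this case.

\begin{question}
On $\ZZ$ with $S=\{-1,1\}$, does the proportion of gates that define an ergodic lattice gas tend to $1$ as $q\to\infty$?
\end{question}

\subsection{Stronger forms of chaos}

A group with an element of infinite order admits a reversible CA with the Kolmogorov property, namely a shift. Theorem~\ref{thm:K} and Remark~\ref{rem:cones} provide one on many torsion groups. We do not know how to dispense with the cone, nor whether the Kolmogorov property can be improved.

\begin{question}
Does Theorem~\ref{thm:K} hold on every Cayley graph with a non-trivial percolation threshold? Is a typical lattice gas on $\ZZ^2$ measurably isomorphic to a Bernoulli shift?
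\end{question}

\subsection{Other measures and small alphabets}

A mixing CA drives every initial measure that is absolutely continuous with respect to $\mu$ weakly towards $\mu$. Non-uniform Bernoulli measures are singular with respect to $\mu$, and are not covered by our results.

\begin{question}
Let $\varphi$ be a lattice gas on $\ZZ^2$ with a small reflection coefficient, and let $\nu$ be a Bernoulli measure whose marginal is close to uniform. Does $\varphi^t\nu$ converge weakly to $\mu$?
\end{question}

Finally, the alphabets that we use are large, and we have not tried to optimize the constants.

\begin{question}
Does every infinite finitely generated group admit a mixing CA with two symbols?
\end{question}

\end{document}
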